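\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}

\title{The area of a random Poisson polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
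\maketitle

\begin{abstract}
We determine the law of the area of the typical polygon cut out of the plane
by an isotropic Poisson line process, a problem raised by Goudsmit in 1945.
The characteristic function is first expanded in integrals over the edge
vectors of convex polygons. We then sum this series in terms of the
eigenvalues of a harmonic oscillator with a complex inverse-square
perturbation. A finite formula for every moment follows. With $\pi$ polygons
per unit area, the fifth moment is $16\pi^3/13+3360\pi/143$ and the sixth is
$2\pi^4+1467\pi^2/14+5445/16$. A companion calculation gives the whole
distribution of the number of sides, and of the perimeter, through a
one-dimensional integral of an explicit positive series.
\end{abstract}

\section{The line model}
Identify the plane with $\C$ and write $\mathrm dz$ for planar Lebesgue
measure. The lines $\{z:\im(ze^{-i\theta})=\rho\}$ are sampled from a Poisson
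process of intensity $\mathrm d\theta\dd\rho$ on $[0,\pi)\times\R$. For a
compact convex set $K$ let $A(K)$ be its area and $L(K)$ its perimeter, a
segment being counted twice. By Cauchy's formula,
\begin{equation}\label{eq:void}
 \Prob(\text{no line meets }K)=e^{-L(K)}.
\end{equation}
The lines divide the plane into convex polygons, on average $\pi$ of them per
unit area. Other intensities differ only by a dilation. Let $P$ be the
typical polygon, and let $A$, $L$ and $N$ be its area, perimeter and number
of sides. The polygon $P_0$ containing the origin satisfies
\begin{equation}\label{eq:palm}
 \E f(P_0)=\pi\,\E\int_P f(P-z)\dd z
\end{equation}
for every measurable $f\geq0$. These facts are in \cite[Chapter~10]{SW}.

\medskip

Goudsmit \cite{Goudsmit} asked for the distribution of $A$ and found its
first two moments. The third, which goes back to D.~G.~Kendall, is recorded
by Miles \cite{Miles}; see also Richards \cite{Richards}. Tanner
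\cite{Tanner2} carried the calculation of low-order moments further, and
Crain and Miles \cite{CM} simulated the law. For the number of sides, Miles
found $\Prob(N=3)$ and Tanner \cite{Tanner1} found $\Prob(N=4)$. The closest
general result is that of Calka \cite{Calka}, who writes the law of $P$ on
each event $\{N=n\}$ as an integral whose dimension grows with $n$. Large and
many-sided polygons are treated asymptotically in \cite{Goldman,HC}. We know
of no earlier evaluation of the law of $A$, of any of its moments beyond the
fourth, or of the law of $N$.

\medskip

The method has a parallel in the paper of Marshall and Martin \cite{MM} on random
cross ratios. They replace each factor in a product of reciprocal squares by
a gamma integral and then complete the square, which leaves a quadratic form
in the gamma parameters. We apply two similar steps to the products that occur
in the perturbation series of an oscillator. The gamma parameters become the
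edge lengths of a convex polygon, and the quadratic form becomes its area.
This gives the characteristic function in Theorem~\ref{thm:law} and the
moments in Theorem~\ref{thm:moments}. Section~\ref{sec:sides} treats $N$ and
$L$, with first powers in place of squares.

Three ideas are borrowed. Convex polygons are encoded by their edge
vectors, as in Sinai \cite{Sinai} and Valtr \cite{Valtr}. A connection
between enclosed area and the oscillator is familiar from L\'evy's formula
for Brownian area. The eigenvalues are located by Dunham's contour method
\cite{Dunham}, for which we supply the uniform error bound needed here.

If $g\geq0$ is a function of $n$ points that is invariant under simultaneous
translation, then \eqref{eq:void} and \eqref{eq:palm} give
\begin{equation}\label{eq:points}
 \pi\,\E\int_{P^n}g
 =\int_{\C^{n-1}}g(0,z_2,\dots,z_n)\,
   e^{-L(\conv\{0,z_2,\dots,z_n\})}\dd z_2\cdots\mathrm dz_n.
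\end{equation}
The perimeter in this formula is at least $2\max|z_j|$. Taking $g=1$ shows
that $\pi\E A^n\leq(\pi/4)^{n-1}(2n-2)!$, so all moments are finite.

\section{A positive formula for the area}
Let $v_1,\dots,v_n\in\C$ have sum zero. Placed end to end in order of
increasing argument, they bound a convex polygon. Denote its area by $a(v)$;
this is zero for $n\leq2$. On the set of such $n$-tuples put
\[
 \mathrm d\mu_n(v)=e^{-|v_1|-\dots-|v_n|}\dd v_1\cdots\mathrm dv_{n-1},
\]
where $\mu_1$ is the unit mass at $v_1=0$. The mass of $\mu_n$ is at most
$(2\pi)^{n-1}$.

\begin{theorem}[Edge formula]\label{thm:edge}
For $m\geq1$, with the convention $0^0=1$,
\begin{equation}\label{eq:edgemoments}
 \pi\,\E A^m=\sum_{n=1}^m\binom mn\int a^{m-n}\dd\mu_n.
\end{equation}
For $\re s\leq0$,
\begin{equation}\label{eq:edge}
 \boxed{\displaystyle
 \pi\,\E\bigl(e^{sA}-1\bigr)
 =\sum_{n=1}^\infty\frac{s^n}{n!}\int e^{sa(v)}\dd\mu_n(v).}
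\end{equation}
\end{theorem}
\begin{proof}
Let $\chi(z)$ be the indicator that $z_1,\dots,z_n$ are in convex position.
Sorting $m$-tuples of points of $P$ according to which of them are vertices
of the convex hull gives
\begin{equation}\label{eq:hull}
 A^m=\sum_{n=1}^m\binom mn\int_{P^n}\chi(z)\,A(\conv z)^{m-n}\dd z.
\end{equation}
We claim that for measurable $f\geq0$,
\begin{equation}\label{eq:toedges}
 \pi\,\E\int_{P^n}\chi(z)f\bigl(A(\conv z)\bigr)\dd z=\int f(a)\dd\mu_n.
\end{equation}
For $n\leq2$ this is \eqref{eq:points}. For $n\geq3$, the right side of
\eqref{eq:points} splits into $(n-1)!$ equal parts according to the cyclic
order of the points. On the part where $z_1=0,z_2,\dots,z_n$ run
anticlockwise, put $v_j=z_{j+1}-z_j$, with $z_{n+1}=0$. This substitution has
Jacobian one. Its image consists of the tuples of sum zero whose arguments
are in cyclic order, and these form one of $(n-1)!$ equal parts of the
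$\mu_n$-integral. This proves \eqref{eq:toedges}, and with it
\eqref{eq:edgemoments}.

For a fixed polygon, multiply \eqref{eq:hull} by $s^m/m!$ and sum to obtain
\[
 e^{sA}-1=\sum_{n\geq1}\frac{s^n}{n!}\int_{P^n}\chi(z)\,e^{sA(\conv z)}\dd z.
\]
When $\re s\leq0$, \eqref{eq:toedges} bounds the expected modulus of the
$n$th term by $(2\pi|s|)^n/n!$. We may therefore take expectations term by
term.
\end{proof}

\section{Evaluation by a perturbed oscillator}
On $L^2(\R)$ let $H_0=\tfrac12(-\mathrm d^2/\mathrm dx^2+x^2-1)$, whose
eigenvalues are $0,1,2,\dots$. For $h>0$ define
\begin{equation}\label{eq:H}
 H_h=H_0+\frac1{(x+ih^{-1/2})^2}=H_0-V_h,\qquad
 V_h(x)=\frac h{(1-i\sqrt h\,x)^2}.
\end{equation}
Since $|V_h|\leq h$, the operator $H_h$ has compact resolvent, and each
eigenvalue is within $h$ of a nonnegative integer. List the eigenvalues as
$\lambda_0(h),\lambda_1(h),\dots$ in order of nondecreasing real part, with
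algebraic multiplicity.

The potential is chosen because of the gamma integral
\begin{equation}\label{eq:gamma}
 V_h(x)=h\int_0^\infty l e^{-l}e^{i\sqrt h\,lx}\dd l.
\end{equation}
In polar coordinates $v=le^{i\theta}$, the weight $le^{-l}\dd l\dd\theta$ is
the weight $e^{-|v|}\dd v$ of one edge in Theorem~\ref{thm:edge}.

\subsection{The Gaussian integral}
For $v_j=l_je^{i\theta_j}$ with $l_j\geq0$, put
$S_m(v)=\sum_jl_je^{im\theta_j}$. This is a continuous symmetric function of
$v$, and $S_1=\sum_jv_j$. When $S_1=0$, Hurwitz's formula for the area reads
\begin{equation}\label{eq:hurwitz}
 a(v)=\frac1{4\pi}\sum_{m\ne\pm1}\frac{|S_m(v)|^2}{1-m^2}.
\end{equation}
Indeed, the support function $f$ of the polygon satisfies
$f+f''=\sum_jl_j\delta_{\theta_j-\pi/2}$, and \eqref{eq:hurwitz} is
Parseval's identity for $a=\frac12\int_0^{2\pi}(f^2-f'^2)$.

The next identity is the standard thermal average for the oscillator.

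\begin{lemma}\label{lem:gauss}
Let $\re\beta>0$, $0<t_1<\dots<t_n<1$ and $\theta_j=2\pi t_j$. Then
\begin{multline*}
 \Tr\Bigl[e^{-\beta(1-t_n)H_0}e^{il_nx}e^{-\beta(t_n-t_{n-1})H_0}
   \cdots e^{il_1x}e^{-\beta t_1H_0}\Bigr]\\
 =\frac1{1-e^{-\beta}}
 \exp\Bigl(-\frac12\sum_{m\in\Z}\frac{\beta|S_m|^2}{\beta^2+4\pi^2m^2}\Bigr).
\end{multline*}
\end{lemma}
\begin{proof}
Both sides are holomorphic in $\beta$, so take $\beta>0$. By Mehler's
formula, the kernel of $e^{-\tau H_0}$ is a constant multiple of
\[
 \exp\Bigl(-\frac{(x^2+y^2)\cosh\tau-2xy}{2\sinh\tau}\Bigr).
\]
The trace is thus a multiple of
$\int_{\R^n}\exp(-\frac12x^TBx+il\cdot x)\dd x$ for a positive definite
matrix $B$. Completing the square, and fixing the constant at $l=0$, gives
$(1-e^{-\beta})^{-1}\exp(-\frac12l^TB^{-1}l)$.

Let $y$ be the continuous $\beta$-periodic function that equals $x_j$ at
$\beta t_j$ and satisfies $y''=y$ between these points. Then $(Bx)_j$ is
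minus the jump of $y'$ at $\beta t_j$. So $B^{-1}$ is the matrix of the Green
function of $1-\mathrm d^2/\mathrm d\tau^2$ on a circle of length $\beta$:
\[
 (B^{-1})_{jk}=\sum_{m\in\Z}
 \frac{\beta\,e^{im(\theta_j-\theta_k)}}{\beta^2+4\pi^2m^2}.\qedhere
\]
\end{proof}

As $\beta\to2\pi i$, the terms $m=\pm1$ force the polygon to close, and the
other terms tend to a multiple of its area.

\begin{proposition}\label{prop:trace}
For $h>0$ and $\beta=\varepsilon+2\pi i$,
\[
 \lim_{\varepsilon\downarrow0}\sum_{j\geq0}
 \bigl(e^{-\beta\lambda_j(h)}-e^{-\beta j}\bigr)
 =\frac{2\pi^2}h\,\E\bigl(e^{ihA}-1\bigr).
\]
\end{proposition}
\begin{proof}
Start from the perturbation series
\[
 e^{-\beta H_h}-e^{-\beta H_0}=\sum_{n\geq1}\beta^n
 \int_{0<t_1<\dots<t_n<1}
 e^{-\beta(1-t_n)H_0}V_h\cdots V_he^{-\beta t_1H_0}\dd t.
\]
H\"older's inequality bounds the trace norm of the integrand by
$h^n\Tr e^{-\varepsilon H_0}$, so the series converges in trace norm. By
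Lidskii's theorem \cite{Simon} and spectral mapping, the trace of the left
side is the sum in the statement. Insert \eqref{eq:gamma} for each factor
$V_h$, apply Lemma~\ref{lem:gauss}, and remove the ordering by symmetry. The
trace becomes
\begin{equation}\label{eq:dyson}
 \frac1{1-e^{-\varepsilon}}\sum_{n\geq1}\frac1{n!}
 \Bigl(\frac{\beta h}{2\pi}\Bigr)^n\int_{\C^n}
 \exp\Bigl(-\sum_j|v_j|-\frac{h|S_1|^2}{2\varepsilon}
           -hR_\varepsilon(v)\Bigr)\dd v,
\end{equation}
where
\[
 R_\varepsilon(v)=\frac{|S_1|^2}{2(\varepsilon+4\pi i)}
 +\frac12\sum_{m\ne\pm1}\frac{\beta|S_m|^2}{\beta^2+4\pi^2m^2}.
\]
We have $\re R_\varepsilon\geq0$, because
\[
 \frac{2\beta}{\beta^2+4\pi^2m^2}
 =\frac1{\beta+2\pi im}+\frac1{\beta-2\pi im}.
\]
Also $R_\varepsilon(v)$ is jointly continuous for $\varepsilon\geq0$, and
\eqref{eq:hurwitz} gives $R_0(v)=-ia(v)$ when $S_1=0$.

Substitute $v_n=\sqrt\varepsilon\,\omega-v_1-\dots-v_{n-1}$, which has
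Jacobian $\varepsilon$. The exponential in \eqref{eq:dyson} is dominated by
$\exp(-\sum_{j<n}|v_j|-h|\omega|^2/2)$, whose integral is $(2\pi)^n/h$.
Dominated convergence applies to the integrals and to the sum over $n$. The
limit is
\[
 \frac{2\pi}h\sum_{n\geq1}\frac{(ih)^n}{n!}\int e^{iha(v)}\dd\mu_n(v),
\]
and Theorem~\ref{thm:edge} completes the proof.
\end{proof}

\subsection{Location of the eigenvalues}
Put $\zeta=1-i\sqrt h\,x$ and $u=1+h(2\lambda+1)$. The equation
$H_h\phi=\lambda\phi$ becomes
\begin{equation}\label{eq:ode}
 \phi''=\Bigl(\frac q{h^2}+\frac2{\zeta^2}\Bigr)\phi,\qquad
 q=\zeta^2-2\zeta+u,
\end{equation}
on the line $\re\zeta=1$. Write $u=1+k^2$, so that $q$ vanishes at
$\zeta_\pm=1\pm ik$. Off the segment $[\zeta_-,\zeta_+]$ let $p$ be the
square root of $q$ with $p\sim1-\zeta$ at infinity. For $\re u>0$ we have
$p(0)=\sqrt u$, the principal root.

The Riccati equation $\sigma'+\sigma^2=q/h^2+2/\zeta^2$ has the formal
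solution $\sigma=\sum_{n\geq-1}h^n\sigma_n$, where
\begin{equation}\label{eq:riccati}
 \sigma_{-1}=-p,\qquad
 2p\,\sigma_n=\sigma_{n-1}'+\sum_{j=0}^{n-1}\sigma_j\sigma_{n-1-j}
  -\frac2{\zeta^2}\mathbf 1_{\{n=1\}}\quad(n\geq0).
\end{equation}
By induction, for $n\geq0$ the function $p^n\sigma_n$ is a homogeneous
polynomial of degree $n+1$ in $1/\zeta$, $1/(\zeta-\zeta_+)$ and
$1/(\zeta-\zeta_-)$. It is symmetric in the last two, and its coefficients
are rational and independent of $u$. In particular,
\begin{equation}\label{eq:sigmabound}
 |\sigma_n|\leq C_n|p|^{-n}d^{-n-1},\qquad
 |\sigma_n'|\leq C_n|p|^{-n}d^{-n-2},\qquad
 d=\dist(\zeta,\{0,\zeta_+,\zeta_-\}).
\end{equation}
The odd powers of $h$ in the Riccati equation give
$\sigma_{\rm even}=-\sigma_{\rm odd}'/(2\sigma_{\rm odd})$. Hence
$\sigma_2,\sigma_4,\dots$ are derivatives of rational functions and have no
residues. Define
\begin{equation}\label{eq:kappa}
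 \kappa_g(u)=-\Res_{\zeta=0}\sigma_{2g+1},\qquad g\geq0.
\end{equation}
Then $\kappa_0=(1/p)'(0)=u^{-3/2}$, and the description of $p^n\sigma_n$
shows that every $\kappa_g$ lies in $u^{-3/2}\Q[u^{-1}]$.

\begin{lemma}[Uniform quantization rule]\label{lem:wkb}
Fix $h_*>0$ and an integer $G\geq6$. There are $\eta,C>0$ with the following
property. If $0<h\leq h_*$ and $\lambda$ is an eigenvalue of $H_h$ with
$h|u|^{-1/4}\leq\eta$, then
\begin{equation}\label{eq:wkb}
 \dist\Bigl(\lambda+\sum_{g<G}h^{2g+1}\kappa_g(u),\ \Z\Bigr)
 \leq Ch^{2G}|u|^{-3/2}.
\end{equation}
In particular, $\dist(\lambda,\Z)\leq Ch|u|^{-3/2}$.
\end{lemma}
\begin{proof}
All constants depend only on $h_*$ and $G$. The number $k^2=h(2\lambda+1)$ is
within $2h^2$ of $[0,\infty)$. Therefore
$|k|\,|\im k|\leq2h^2\leq2\eta^2(1+|k|)$, and $\eta\leq1/8$ implies
$|\im k|\leq1/4$. It follows that $\re u>0$ and that $|u|$ is comparable with
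$(1+|k|)^2$.

The eigenfunction $\phi$ extends holomorphically to $\re\zeta>0$. We use the
standard asymptotics at an irregular singular point \cite{Wasow}. In a narrow
sector about either vertical direction, \eqref{eq:ode} has solutions
asymptotic to
\[
 (\zeta-1)^\lambda e^{(\zeta-1)^2/(2h)}\quad\text{and}\quad
 (\zeta-1)^{-\lambda-1}e^{-(\zeta-1)^2/(2h)},
\]
and these relations may be differentiated. Since $\phi$ is square integrable
on $\re\zeta=1$, it is a multiple of the first solution at each end.

Consider the two lines $\zeta=1\pm\frac12+i\xi$, $\xi\in\R$. On them
$d\geq1/4$ and
\begin{equation}\label{eq:pbound}
 c\Lambda\leq|p|^2\leq C\Lambda^2,\qquad \Lambda=1+|k|+|\xi|.
\end{equation}
Put $\Sigma=\sum_{n=-1}^{2G}h^n\sigma_n$ and
$\Omega=\Sigma'+\Sigma^2-q/h^2-2/\zeta^2$. The powers of $h$ below $h^{2G}$
cancel in $\Omega$, so \eqref{eq:sigmabound} and \eqref{eq:pbound} give
\begin{equation}\label{eq:residual}
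 |\Omega|\leq Ch^{2G}\Lambda^{-G}.
\end{equation}

On either line, $\im q=\pm\xi+\im k^2$ vanishes at a single point $\xi_0$,
and $|\xi_0|\leq2h_*^2$. Thus $\im p$ has no zero elsewhere. Since
$p\sim1-\zeta$, it is negative for $\xi>\xi_0$ and positive for $\xi<\xi_0$.
Cut the line at $\xi_0$. Then $\re\int\sigma_{-1}\dd\zeta=\int\im p\dd\xi$
decreases as we move outwards along each half-line. Moreover
$\sigma_0=-p'/(2p)$, while $h^n\int|\sigma_n|\dd\xi\leq C$ for
$1\leq n\leq2G$. Consequently, if $\zeta'$ is further out than $\zeta$ on the
same half-line,
\begin{equation}\label{eq:kernel}
 \Bigl|\exp\Bigl(2\int_\zeta^{\zeta'}\Sigma\Bigr)\Bigr|
 \leq C\frac{|p(\zeta)|}{|p(\zeta')|}\leq C\Lambda(\zeta').
\end{equation}

The function $y\exp\int\Sigma$ solves \eqref{eq:ode} when
$y''+2\Sigma y'+\Omega y=0$. On each half-line we solve this equation in the
form
\[
 y(\zeta)=1-\int_\zeta^\infty y',\qquad
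 y'(\zeta)=\int_\zeta^\infty
 \exp\Bigl(2\int_\zeta^{\zeta'}\Sigma\Bigr)\Omega(\zeta')y(\zeta')\dd\zeta'.
\]
By \eqref{eq:residual} and \eqref{eq:kernel}, the last integral has modulus
at most $Ch^{2G}\Lambda^{2-G}\sup|y|$. Its integral along the half-line is at
most $\sup|y|$ times
\[
 Ch^{2G}(1+|k|)^{3-G}\leq Ch^{2G}|u|^{-3/2}\leq C\eta^6.
\]
For small $\eta$, iteration therefore gives a solution with $|y-1|\leq1/2$
and $\int|y'/y|\dd\xi\leq Ch^{2G}|u|^{-3/2}$. The resulting solution of
\eqref{eq:ode} decays along the half-line, so it is a multiple of $\phi$.
Hence $\phi$ has no zeros on the two lines, and on each of them
\[
 \int_\R|\phi'/\phi-\Sigma|\dd\xi\leq Ch^{2G}|u|^{-3/2}.
\]

Apply the argument principle to $\phi$ on a tall rectangle with sides on
these lines. On the horizontal sides, $\phi'/\phi-\Sigma$ tends to zero as
the height grows. So $(2\pi i)^{-1}\oint\Sigma$ is within
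$Ch^{2G}|u|^{-3/2}$ of an integer. The rectangle encloses
$[\zeta_-,\zeta_+]$ and excludes $0$. The integral therefore equals the
coefficient of $1/\zeta$ in $\Sigma$ at infinity, less the residue at $0$. At
infinity, $\sigma_{-1}/h$ contributes $k^2/(2h)=\lambda+\frac12$, the term
$\sigma_0$ contributes $-\frac12$, and the other terms are $O(\zeta^{-2})$.
Together with \eqref{eq:kappa}, this proves \eqref{eq:wkb}.
\end{proof}

\subsection{The characteristic function}
\begin{theorem}[The law of the area]\label{thm:law}
For every $h>0$,
\begin{equation}\label{eq:law}
 \boxed{\displaystyle
 \E e^{ihA}=1+\frac h{2\pi^2}\sum_{j=0}^\infty
 \bigl(e^{-2\pi i\lambda_j(h)}-1\bigr),}
\end{equation}
where $\lambda_j(h)$ are the eigenvalues of \eqref{eq:H}. They satisfy
$\lambda_j(h)=j+O(j^{-3/2})$ for fixed $h$, so the series converges
absolutely.
\end{theorem}
\begin{proof}
Fix $h_*$. If $0<h\leq h_*$ and $\re\lambda\geq J\geq1$, then $|u|\geq1+2hJ$
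and
\[
 h|u|^{-3/2}\leq h|u|^{-1/4}\leq h_*^{3/4}(2J)^{-1/4}.
\]
Take $J$ large. By Lemma~\ref{lem:wkb}, no $H_h$ with $0\leq h\leq h_*$ has
an eigenvalue on a line $\re\lambda=j+\frac12$ with integer $j\geq J$. The
potential $V_h$ is continuous in $h$ in the supremum norm, with $V_0=0$, and
the spectrum stays within $h_*$ of $[0,\infty)$. The rank of the spectral
projection for $\re\lambda<j+\frac12$ is therefore independent of $h$, and
equals $j+1$.

For $j>J$ the integer nearest to $\lambda_j$ is thus $j$, and the lemma shows
that $\delta_j:=j-\lambda_j$ is $O(j^{-3/2})$. The sum in
Proposition~\ref{prop:trace} equals
$\sum_je^{-\varepsilon j}(e^{\beta\delta_j}-1)$. Dominated convergence now
gives \eqref{eq:law}.
\end{proof}

Negative $h$ are obtained by conjugation, so \eqref{eq:law} determines the
distribution of $A$. By \eqref{eq:palm} it also determines that of $A(P_0)$,
which is the same distribution weighted by $\pi A$.

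\section{Moments and special values}
Define a formal power series $D=\sum_{g\geq0}h^{2g}d_g(w)$ by
\begin{equation}\label{eq:D}
 D=\sum_{g\geq0}h^{2g}\kappa_g(w-2h^2D).
\end{equation}
This determines each $d_g$ from its predecessors, as an element of
$w^{-3/2}\Q[w^{-1/2}]$. Write $t/\sinh t=\sum_{m\geq0}b_mt^{2m}$, and for
$\alpha>1$ set
\begin{align}\label{eq:T}
 \mathcal T(w^{-\alpha})
 &=\frac12\sum_{m\geq0}b_m\frac{\Gamma(\alpha+2m-1)}{\Gamma(\alpha)}h^{2m}
 \nonumber\\
 &=\frac1{2(\alpha-1)}-\frac\alpha{12}h^2
   +\frac{7\alpha(\alpha+1)(\alpha+2)}{720}h^4-\cdots.
\end{align}
Extend $\mathcal T$ linearly over power series in $h$, and let $c_{r,g}$ be
the coefficient of $h^{2g}$ in $\mathcal T(D^r)$. Each $c_{r,g}$ is a
rational number, obtained from \eqref{eq:riccati} in finitely many steps.

\begin{theorem}[All moments of the area]\label{thm:moments}
For every $n\geq1$,
\begin{equation}\label{eq:moments}
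 \boxed{\displaystyle
 \E A^n=\frac{n!}{2\pi^2}\sum_{\substack{r+2g=n\\ r\geq1,\ g\geq0}}
 (-1)^g\frac{(2\pi)^r}{r!}\,c_{r,g}.}
\end{equation}
In particular, every moment $\E A(P_0)^n=\pi\E A^{n+1}$ is a polynomial in
$\pi$ with rational coefficients.
\end{theorem}
\begin{proof}
Fix $G\geq6$, let $h$ be small, and put $w_j=1+h(2j+1)$. The discs of radius
$h$ about the nonnegative integers are disjoint, and by continuity each
contains one eigenvalue. Thus $|\delta_j|\leq h$ for all $j$, and
Lemma~\ref{lem:wkb} applies to every eigenvalue. It gives
\[
 \delta_j=\sum_{g<G}h^{2g+1}\kappa_g(w_j-2h\delta_j)+O(h^{2G}w_j^{-3/2}),
\]
uniformly in $j$. Each derivative of each $\kappa_g$ is $O(|u|^{-3/2})$ in
$\re u\geq1/2$. By Taylor's theorem and \eqref{eq:D}, the truncation of $hD$
satisfies the same equation with an error of the same order. The sum on the
right has Lipschitz constant $O(h^2)$ as a function of $\delta_j$.
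Subtracting the two equations yields
\begin{equation}\label{eq:delta}
 \delta_j=\sum_{g<G}h^{2g+1}d_g(w_j)+O(h^{2G}w_j^{-3/2}).
\end{equation}

For $\alpha>1$, another gamma integral gives
\[
 h\sum_{j\geq0}w_j^{-\alpha}
 =\frac1{2\Gamma(\alpha)}\int_0^\infty
   t^{\alpha-2}e^{-t}\frac{ht}{\sinh ht}\dd t.
\]
All derivatives of $t/\sinh t$ are bounded on $\R$, so this has the
asymptotic expansion \eqref{eq:T} as $h\downarrow0$. In particular
$h\sum_jw_j^{-3/2}$ is bounded, and the errors in \eqref{eq:delta} contribute
$O(h^{2G})$ to \eqref{eq:law}. The same holds for the remainder after
expanding $e^{2\pi i\delta_j}$ to order $2G-1$. As $G$ is arbitrary,
\[
 \E e^{ihA}\sim1+\frac1{2\pi^2}\sum_{r\geq1}
 \frac{(2\pi ih)^r}{r!}\,\mathcal T(D^r)\qquad(h\downarrow0).
\]
All moments of $A$ are finite, so the coefficient of $h^n$ on the left is
$i^n\E A^n/n!$.
\end{proof}

\subsection{The first six moments}
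The residues are found most quickly by putting $Q=q+2h^2/\zeta^2$ and solving
$\sigma'+\sigma^2=Q/h^2$ in terms of $Q$. Up to exact derivatives, which have
no residue,
\[
 -\sigma_{\rm odd}=\frac{Q^{1/2}}h+\frac{hQ''}{48Q^{3/2}}
 +\frac{h^3(2QQ''''-7Q''^2)}{1536\,Q^{7/2}}+\cdots.
\]
The omitted terms are regular at $\zeta=0$ below order $h^7$. Expanding in
$h$ gives
\begin{align*}
 \kappa_1&=\Res_{\zeta=0}\Bigl(-\frac1{4\zeta^4q^{3/2}}
    -\frac1{8\zeta^2q^{5/2}}\Bigr)
   =\frac54u^{-7/2}-\frac{35}8u^{-9/2},\\
 \kappa_2&=\Res_{\zeta=0}\Bigl(\frac1{16\zeta^6q^{5/2}}
    +\frac3{32\zeta^4q^{7/2}}+\frac{49}{384\zeta^2q^{9/2}}\Bigr)\\
   &=\frac{21}{32}u^{-11/2}-\frac{231}{32}u^{-13/2}
     +\frac{3003}{128}u^{-15/2}.
\end{align*}
From \eqref{eq:D} we get $d_0=w^{-3/2}$, $d_1=\kappa_1-(\kappa_0^2)'$ and
$d_2=\kappa_2-2(\kappa_0\kappa_1)'+\frac23(\kappa_0^3)''$. Explicitly,
\begin{align*}
 d_1&=\frac54w^{-7/2}+3w^{-4}-\frac{35}8w^{-9/2},\\
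 d_2&=\frac{21}{32}w^{-11/2}+\frac{25}2w^{-6}+\frac{297}{32}w^{-13/2}
      -\frac{105}2w^{-7}+\frac{3003}{128}w^{-15/2}.
\end{align*}
Applying \eqref{eq:T},
\begin{gather*}
 c_{r,0}=\frac1{3r-2},\qquad
 c_{r,1}=\frac r2\Bigl(\frac5{2(3r+2)}+\frac2{r+1}
           -\frac{35}{4(3r+4)}-\frac14\Bigr),\\
 c_{1,2}=\frac12\Bigl(-\frac{155}{192}+\frac{53}{96}+\frac{49}{192}\Bigr)=0,
 \qquad
 c_{2,2}=\frac12\Bigl(-\frac{533}{384}+\frac76+\frac76\Bigr)=\frac{121}{256}.
\end{gather*}
For $r=1,2,3,4$ the values of $c_{r,1}$ are $0$, $-7/48$, $-42/143$ and
$-489/1120$. Theorem~\ref{thm:moments} returns the classical moments
$\E A=1/\pi$, $\E A^2=1/2$ and $\E A^3=4\pi/7$, and continues with
\begin{equation}\label{eq:values}
 \boxed{\begin{aligned}
 \E A^4&=\frac{4\pi^2}5+\frac72=11.3956\ldots,\\
 \E A^5&=\frac{16\pi^3}{13}+\frac{3360\pi}{143}=111.978\ldots,\\
 \E A^6&=2\pi^4+\frac{1467\pi^2}{14}+\frac{5445}{16}=1569.32\ldots.
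 \end{aligned}}
\end{equation}

\section{Sides and perimeter}\label{sec:sides}
We now use the edges of $P$ itself. Their lengths carry the weight
$e^{-l}\dd l$, so the gamma integrals produce first powers. For
$0\leq x\leq1$ put $f_0=1$ and
\begin{equation}\label{eq:f}
 f_r(x)=\Bigl(\frac{1-x}{1+x}\Bigr)^r
 \sum_{1=m_0<m_1<\dots<m_r}\ \prod_{j=1}^r
 \frac{1-(-x)^{m_j-m_{j-1}}}{m_j^2-1},
\end{equation}
the sum being over integers. Every term is nonnegative, and
$f_r\leq(3/4)^r/r!$ because $\sum_{m\geq2}(m^2-1)^{-1}=3/4$. Hence
$F(z,x)=\sum_rf_r(x)z^r$ is entire in $z$.

\begin{theorem}[The laws of $N$ and $L$]\label{thm:sides}
For all $z\in\C$,
\begin{equation}\label{eq:sides}
 \boxed{\displaystyle
 \sum_{n=0}^\infty\Prob(N\geq n+3)\,z^n=\int_0^1F(z,x)^2\dd x.}
\end{equation}
If $I_n=\sum_{r=0}^n\int_0^1f_rf_{n-r}\dd x$ denotes the coefficient of
$z^n$, then for $t\geq0$,
\begin{equation}\label{eq:perimeter}
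 \Prob(L>t)=e^{-t}\sum_{n=0}^\infty I_n\frac{t^n}{n!}.
\end{equation}
\end{theorem}
\begin{proof}
Let $n\geq3$. Traverse a convex $n$-gon anticlockwise, and label its edges
$l_je^{i\theta_j}$ so that $0\leq\theta_1<\dots<\theta_n<2\pi$. Put
$\gamma_j=\theta_{j+1}-\theta_j$, where $\theta_{n+1}=\theta_1+2\pi$. All
$\theta$-integrals below are over this ordered region. The offsets $\rho_j$
of the $n$ lines are determined by the initial vertex and by
$l_1,\dots,l_{n-2}$, with Jacobian
$\sin\gamma_n\prod_{j\leq n-2}\sin\gamma_j$. The Slivnyak--Mecke formula
\cite{SW} and \eqref{eq:void} therefore give
\begin{equation}\label{eq:mecke}
 \pi\,\Prob(N=n)=\Psi_n(0),\qquad
 \Psi_n(y)=\int\psi_\theta(y)\prod_{j=1}^n\sin\gamma_j\dd\theta,
\end{equation}
where
\[
 \psi_\theta(y)=\frac1{|\sin\gamma_{n-1}|}
 \int e^{-l_1-\dots-l_n}\mathbf 1_{\{l_1,\dots,l_n>0\}}
 \dd l_1\cdots\mathrm dl_{n-2}
\]
and $l_{n-1},l_n$ are found from $\sum_jl_je^{i\theta_j}=y$. No restriction
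$\gamma_j<\pi$ is needed in \eqref{eq:mecke}, since $\psi_\theta(0)=0$ when
some gap exceeds $\pi$.

The function $\psi_\theta$ is the density of $\sum_jl_je^{i\theta_j}$ for
independent standard exponential variables $l_j$. It is continuous when no
two directions are parallel, and $|\sin\gamma_{n-1}|\psi_\theta\leq1$. So
$\Psi_n$ is bounded, continuous and integrable. By cyclic symmetry its
Fourier transform is radial, with value at radius $k$ equal to
\begin{equation}\label{eq:Tn}
 T_n(k)=\int\prod_{j=1}^nW(\theta_j)\sin\gamma_j\dd\theta,\qquad
 W(\theta)=\frac1{1-ik\cos\theta}.
\end{equation}
Define $T_1$ and $T_2$ by the same integral.

Let $M(z)$ be the monodromy matrix of $y''+y=zWy$ over $[0,2\pi]$. Iterating
the variation of constants formula gives $\tr M(z)=2+\sum_{n\geq1}T_nz^n$.
For $0<\nu<1$, let $R$ be the inverse of
$-\mathrm d^2/\mathrm d\theta^2-1$ on functions satisfying
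$y(\theta+2\pi)=e^{2\pi i\nu}y(\theta)$. It is of trace class, with
eigenvalues $((m+\nu)^2-1)^{-1}$ for $m\in\Z$. Hill's formula \cite{MW}
states that
\begin{equation}\label{eq:hill}
 \det(1+zRW)=\frac{\tr M(z)-2\cos2\pi\nu}{4\sin^2\pi\nu}.
\end{equation}
It holds for complex $W$. Indeed, $R$ differs by rank two from the Volterra
operator $R_0$ that solves the initial value problem. Since
$\det(1+zR_0W)=1$, the left side reduces to the $2\times2$ determinant
$\det(M(z)-e^{2\pi i\nu})/(1-e^{2\pi i\nu})^2$, and $\det M(z)=1$.

Put $k^2=4x/(1-x)^2$ with $0\leq x<1$, and $b=(1-x)/(1+x)$. The Fourier
coefficients of $W$ are $b(i\sqrt x)^{|m|}$. Row reduction shows that the
principal minor of its Toeplitz matrix on the indices $m_1<\dots<m_n$ is
$b^n\prod_{j<n}(1-(-x)^{m_{j+1}-m_j})$. Expanding \eqref{eq:hill} in
principal minors, we obtain
\[
 T_n=4b^n\sin^2\pi\nu\sum_{m_1<\dots<m_n}
 \frac{\prod_{j<n}\bigl(1-(-x)^{m_{j+1}-m_j}\bigr)}
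      {\prod_{j\leq n}\bigl((m_j+\nu)^2-1\bigr)}.
\]
Let $\nu\to0$, using dominated convergence. Only index sets containing both
$1$ and $-1$ survive, and those two denominators combine with $4\sin^2\pi\nu$
to give $-\pi^2$. In the generating function, the indices above $1$
contribute $F(z,x)$, and so do the indices below $-1$. The range between $-1$
and $1$ contributes $1-x^2$ if $0$ is absent, and $-bz(1+x)^2=-z(1-x^2)$ if
it is present. Thus
\[
 \sum_nT_nz^n=\pi^2z^2(z-1)\frac{(1-x)^3}{1+x}F(z,x)^2.
\]
Since $k\dd k=2(1+x)(1-x)^{-3}\dd x$, each $T_n$ is integrable over the
plane. Fourier inversion gives
\[
 \Prob(N=n)=\frac1{2\pi^2}\int_0^\infty T_n(k)\,k\dd k=I_{n-3}-I_{n-2}.
\]
As $I_n\to0$, summation proves \eqref{eq:sides}.

Finally, separate $L=\sum_jl_j$ from the proportions $l_j/L$ in
$\psi_\theta(0)$. This recovers Miles's observation \cite{Miles} that, given
$N=n$, the perimeter has the gamma law of shape $n-2$. Hence
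$\Prob(L>t\mid N=n)=e^{-t}\sum_{m\leq n-3}t^m/m!$, and averaging over $n$
gives \eqref{eq:perimeter}.
\end{proof}

\subsection{A recurrence for the integrand}
The nested sums need not be evaluated separately. Start with $X_1=Y_1=1$ and,
for $m\geq2$, set
\[
 \Delta_m=\frac{bz\,(X_{m-1}+xY_{m-1})}{m^2-1},\qquad
 X_m=X_{m-1}+\Delta_m,\qquad Y_m=-xY_{m-1}+\Delta_m.
\]
Here $X_m$ is the sum of the terms of $F$ whose last index $m_r$ is at most
$m$, and $Y_m$ is the same sum weighted by $(-x)^{m-m_r}$. Therefore
$F=\lim X_m$.

\section{Independent checks}
The following calculations are exact, and none is used in the proofs above.

The fourth moment can be found without the oscillator. The Fourier transform
of $e^{-|v|}$ is $2\pi(1+k^2)^{-3/2}$, so inversion shows that $\mu_n$ has
mass $(2\pi)^{n-1}/(3n-2)$. In terms of the side lengths of a triangle,
$a\dd\mu_3=2\pi l_1l_2l_3e^{-l_1-l_2-l_3}\dd l$. Writing the sides as $y+z$,
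$z+x$ and $x+y$ gives
\[
 \int a\dd\mu_3=4\pi\int_{(0,\infty)^3}(x+y)(y+z)(z+x)e^{-2(x+y+z)}
 \dd x\dd y\dd z=\frac{7\pi}8.
\]
By \eqref{eq:edgemoments}, $\pi\E A^4=(2\pi)^3/10+4\cdot7\pi/8$, in agreement
with \eqref{eq:values}.

For the lowest eigenvalue, ordinary perturbation theory contributes
$h-\frac32h^2+\frac{15}4h^3+\cdots$ to $\delta_0$ at first order in $V_h$,
and $-2h^3+\cdots$ at second order. Formula \eqref{eq:delta} with $w_0=1+h$
gives the same total,
\[
 \delta_0=h-\tfrac32h^2+\tfrac74h^3+O(h^4).
\]

For the number of sides, $I_0=1$ confirms that the probabilities sum to one.
Partial fractions in \eqref{eq:f} give
\[
 f_1(x)=\frac{1-x}{2x^2}\bigl(x-(1-x)\log(1+x)\bigr),\qquad
 I_1=2\int_0^1f_1(x)\dd x=\frac{\pi^2}6-1.
\]
Hence $\Prob(N=3)=2-\pi^2/6$, which is the value found by Miles.

\end{document}
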